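\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\ve{\varepsilon}
\def\ee{\mathbf e}
\def\one{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title{Fluctuations of Fisher-KPP fronts with multiplicative space-time noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use a nonlinear Feynman-Kac formula to locate the front of the Fisher-KPP
equation with linear multiplicative space-time noise. For white noise on the
line, the front has fluctuations of order $t^{1/3}$, and their limit law is the
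GSE Tracy-Widom distribution. For weak and spatially smooth noise in dimension
$d\ge3$, the distance of the front from Bramson's deterministic position is
tight. This confirms, in these two regimes, the conjecture of Tripathy, Rocco,
Casademunt and van Saarloos on the fluctuations of pulled fronts.
\end{abstract}

\section{Introduction}

Kolmogorov, Petrovskii and Piskunov \cite{kpp} showed that the equation
$\partial_tu=\frac12\Delta u+\rho u-u^2$, started from a step, develops a front
with speed $c=\sqrt{2\rho}$. Such a front is called \emph{pulled}, because its
speed is determined by the linearization at $u=0$. Bramson \cite{bramson} used
the Feynman-Kac formula to locate it at $ct-\frac3{2c}\log t+O(1)$. This paper
deals with the same question when the growth rate fluctuates randomly in space
and time.

Let $\dot B$ be a Gaussian noise which is white in time, and consider the It\^o
equation
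\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+f(u)+\beta u\dot B,\qquad u(0,\cdot)=u_0,\qquad
(t,x)\in(0,\infty)\times\R^d .
\end{equation}
Here $f$ is concave with $f(0)=0$ and $f'(0)=\rho>0$, for instance $\rho u-u^2$
or $\rho u-u^3$, and $u_0$ vanishes for large $x_1$. With
$\ee=(1,0,\dots,0)$, the position of the front at level $\theta>0$ is
\[
R_\theta(t)=\sup\{r\in\R:\ u(t,r\ee)\ge\theta\}.
\]

A front in $\R^d$ is a graph over $\R^{d-1}$. The usual theory of growing
interfaces would therefore describe it by the Kardar-Parisi-Zhang (KPZ)
equation on $\R^{d-1}$. It would then diffuse when $d=1$, and be rough at every
noise strength when $d=3$. Rocco, Ebert and van Saarloos \cite{res} observed
instead that the one-dimensional front is subdiffusive, and proposed the
exponent $1/4$. Tripathy and van Saarloos \cite{ts}, and then Tripathy, Rocco,
Casademunt and van Saarloos \cite{trcs}, conjectured that a pulled front in
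$\R^d$ fluctuates like the KPZ equation on $\R^d$, one dimension higher than
expected. The conjecture gives the exponent $1/3$ for $d=1$. Since the KPZ
equation has a smooth phase in dimensions three and higher (see e.g.
\cite{mu}), it also gives bounded fluctuations at weak noise as soon as $d=3$.

Our aim is to prove both statements. First, let $d=1$, let $\dot B$ be
space-time white noise, and suppose that the almost sure growth rate
$\rho-\beta^4/24$ of the linearized equation is positive. Theorem \ref{thm1}
states that, for every $\theta>0$,
\begin{equation}\label{res1}
\frac{c\,(R_\theta(t)-ct)}{(\beta^4t/2)^{1/3}}\ \Longrightarrow\
\mathrm{TW}_{\rm GSE},\qquad c=\sqrt{2\rho-\beta^4/12}.
\end{equation}
The limit is the symplectic Tracy-Widom law, which belongs to KPZ growth in a
\emph{half-space}. Second, let $d\ge3$, let the noise be smooth in space, and
let $\beta$ be small. Theorem \ref{thm2} states that
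\begin{equation}\label{res2}
R_\theta(t)-ct+\frac3{2c}\log t\quad\text{is tight as }t\to\infty,\qquad
c=\sqrt{2\rho}.
\end{equation}

Let us place these results in the mathematical literature. For noise which is
constant in space, the speed of the front was found by \O ksendal, V\aa ge and
Zhao \cite{ovz}. For the corresponding branching random walk, Mallein and
Mi\l o\'s \cite{mm} showed that the front follows a random walk up to a
logarithmic correction. For one-dimensional environments which are constant in
time, Nolen \cite{nolen} and \v Cern\'y and Drewitz \cite{cd} proved central
limit theorems. The fluctuations found in \cite{mm,nolen,cd} are Gaussian and
of order $\sqrt t$. For environments depending on both variables, Comets and
Yoshida \cite{cy} expressed the growth rates of branching random walks through
the free energy of directed polymers, which is a first-order result.
Demographic noise $\sqrt{u(1-u)}\,\dot B$, studied by Mueller, Mytnik and
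Quastel \cite{mmq}, acts as a cutoff at small densities, and the conjecture is
not expected to apply to it \cite{moro}. We know of no earlier proof of the
exponent $1/3$, or of tightness, for \eqref{spde}.

Our starting point is the nonlinear Feynman-Kac formula of Song, Song and Zhang
\cite{ssz}, which extends that of Pardoux and Peng \cite{pp} to space-time
noise. Their idea is to follow the solution along an independent Brownian path
$X_s=x+W_s$. For regular coefficients, $Y_s=u(t-s,X_s)$ solves the backward
doubly stochastic differential equation
\[
Y_s=u_0(X_t)+\int_s^tf(Y_r)dr+\beta\int_s^tY_r\,\overleftarrow B(dr,X_r)
-\int_s^tZ_rdW_r ,
\]
driven by the time-reversed noise along the path. If we write
$f(u)=(\rho-K(u))u$, this equation can be solved as a linear one. Then $u$
becomes the partition function of a directed polymer which is killed at rate
$K(u)$. White noise is not covered by \cite{ssz}, so we prove this integrated
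form directly.

As in the deterministic theory \cite{bramson,hnrr}, the killing acts as an
absorbing wall. The difficulty is that the wall now sits at the unknown front
and depends on the same noise as the polymer. On the line we replace it by two
deterministic walls, at a distance of order $t^{1/3}$ behind and ahead of $ct$.
We show that the two walls give the same limit law, and that mass can be
carried between the front and the forward wall at a negligible extra cost.
The limit law itself comes from the work of Imamura, Mucciconi and Sasamoto
\cite{ims} and Parekh \cite{parekh} on the half-line KPZ equation; we derive no
new exact formula. We do not treat $d=2$ or strong noise in $d\ge3$, where the
KPZ exponents themselves are unknown.

Section 2 collects the assumptions and some facts on polymer measures. Section
3 contains the Feynman-Kac formula and its consequences for the transport of
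mass. We prove \eqref{res1} in Section 4 and \eqref{res2} in Section 5.

The value of the constant $C$ may change from line to line. We write
$X_t\le O_P(r_t)$ if the positive part of $X_t/r_t$ is tight as $t\to\infty$.

\section{Preliminaries on polymer measures}

Let $\xi$ be white noise on $\R\times\R^d$, with filtration $(\cF_t)$, and let
$\beta>0$. We consider two types of noise.
\begin{description}
\item[(H1)] $d=1$ and $\dot B=\xi$.
\item[(H2)] $d\ge3$ and $\dot B=\phi*\xi$ (convolution in space), where
$0\le\phi\in C_c^\infty(\R^d)$ and $\int\phi=1$.
\end{description}
For noise of the form $\phi*\xi$ the spatial covariance is
$q(x)=\int\phi(x+y)\phi(y)dy$. The following conditions are always in force.
\begin{description}
\item[(A)] $f\in C^2[0,\infty)$ is concave, has polynomial growth and is
negative for large $u$. Moreover $f(0)=0$ and $\rho=f'(0)>0$.
\item[(B)] $u_0\ge0$ is deterministic, bounded and continuous, vanishes for
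large $x_1$, and satisfies $u_0\ge c_0>0$ on the slab $\{0\le x_1\le2\}$.
\end{description}
Put $K(u)=\rho-f(u)/u$ and $k(u)=uK(u)$. Both functions are nonnegative and
nondecreasing, $k$ is $C^1$, and for some integer $p\ge1$,
\begin{equation}\label{Kbound}
K(u)\le C(u+u^p).
\end{equation}
A solution of \eqref{spde} means a nonnegative, continuous, adapted mild
solution with $\sup_{t\le T,\,x}\E u(t,x)^n<\infty$ for all $T$ and $n$. One is
obtained in the standard way: approximate $f$ from above by Lipschitz concave
functions and use the comparison theorem (see \cite{shiga}). The approximations
decrease and are dominated by the solution of the linear equation. Uniqueness
will follow from Lemma \ref{comp}.

Let $p_t$ be the heat kernel, and let $G(s,y;t,x)$ be the fundamental solution
of $\partial_tG=\frac12\Delta G+\rho G+\beta G\dot B$. The polymer measure
$M_s^{t,x}$ is the finite random measure on continuous paths
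$(X_r)_{s\le r\le t}$ with $X_t=x$ whose finite-dimensional densities are the
products of the kernels $G$. We write $M[F]=\int F\,dM$. For spatially smooth
noise,
\[
M_s^{t,x}(dX)=\exp\Big(\rho(t-s)+\beta\int_s^tB(dr,X_r)
-\tfrac12\beta^2q(0)(t-s)\Big)P^{t,x}(dX),
\]
where $P^{t,x}$ is the law of Brownian motion run backward from $(t,x)$. Under
{\bf(H1)}, $M_s^{t,x}$ is the unnormalized continuum directed polymer
\cite{akq,ajrs}. We use the following standard properties (see
\cite{bc,akq,ajrs} for white noise).
\begin{description}
\item[(P1)] $M_s^{t,x}$ depends only on the noise in $[s,t]$, and its mean is
$e^{\rho(t-s)}P^{t,x}$. If $F$ and $F'$ depend on the path before and after
time $r$ respectively, then
$M_s^{t,x}[FF']=M_r^{t,x}\big[F'\,M_s^{r,X_r}[F]\big]$.
\item[(P2)] The law of $G$ is invariant under translations and time reversal.
For $v\in\R$, the change of variables $Y_r=X_r-vr\ee$ turns $M$ into
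\[
\exp\big(-v\,\ee\cdot(Y_t-Y_s)-\tfrac12v^2(t-s)\big)\widetilde M,
\]
where $\widetilde M$ is built from the sheared white noise $\xi(r,y+vr\ee)$.
In particular, the law of $G(0,y;t,x)/p_t(x-y)$ does not depend on $x,y$.
\item[(P3)] Every positive moment of $G(0,y;t,x)/p_t(x-y)$ is bounded for
bounded $t$, and
\[
\E\sup_{1\le t\le2,\ |x|\le1}G(0,y;t,x)\le Ce^{-|y|^2/8}.
\]
\item[(P4)] Let $\zeta$ be deterministic, bounded and compactly supported.
Replacing $\xi$ by $\xi+\zeta$ multiplies $M$ by
$\exp(\beta\int\bar\zeta(r,X_r)dr)$, where $\bar\zeta=\zeta$ under {\bf(H1)}
and $\bar\zeta=\phi*\zeta$ under {\bf(H2)}.
\end{description}

Let $p_t^+(y,x)=p_t(x-y)(1-e^{-2xy/t})$ be the Dirichlet heat kernel on
$(0,\infty)$. Under {\bf(H1)}, let $G^+(s,y;t,x)$ be the part of $G(s,y;t,x)$
carried by paths which stay positive. Imposing positivity at finitely many
times and passing to the limit, one sees that the chaos expansion of $G^+$ is
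that of $G$ with $p$ replaced by $p^+$. Thus $G^+$ is the Dirichlet fundamental
solution. The expansions also show that $G$ and $G^+$ are the $L^2$ limits of
their analogues for mollified noise.

\begin{lemma}\label{bridge}
For $x,y,z>0$ and $r,s>0$,
\[
\frac{p_r^+(x,z)\,p_s^+(z,y)}{p_{r+s}^+(x,y)}\le C(r\wedge s)^{-1/2}.
\]
\end{lemma}

\begin{proof}
By symmetry let $r\le s$. The left side is the Gaussian density at $z$, with
mean $\bar z=(sx+ry)/(r+s)$ and variance $rs/(r+s)\in[r/2,r]$, times a factor
comparable to
\[
\frac{(1\wedge xz/r)(1\wedge zy/s)}{1\wedge xy/(r+s)}.
\]
This factor is bounded if $xy\ge r+s$. Otherwise it is at most
$2\min\{z/x,z/y',z^2/r\}$, where $y'=ry/(r+s)$. Since
$z\le3\max\{x,y',|z-\bar z|\}$, it is at most $C(1+|z-\bar z|^2/r)$ in both
cases.
\end{proof}

The negative moments in the next lemma come from Talagrand's convexity
argument, as used for polymers in \cite{ch,mf}. From now on $I=[1,2]$.

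\begin{lemma}\label{moments}
(i) Fix $T_0$ and $n$. The $n$-th negative moment of $G(0,y;T,x)/p_T(x-y)$ is
bounded uniformly in $x,y$ and $T\le T_0$. Under {\bf(H1)} the same holds for
$G^+(0,y;T,x)/p_T^+(y,x)$, $x,y>0$.

(ii) Assume {\bf(H2)}. Let $S$ be the set of paths on $[0,T]$ whose first
coordinate stays positive and lies in $I$ at time $0$. Put
$\mathcal W=M_0^{T,x}(S)/\E M_0^{T,x}(S)$. If $\beta$ is small enough, then
$\E\mathcal W^{p+1}+\E\mathcal W^{-1}\le C$ for all $T>0$ and $x_1>0$.
\end{lemma}

\begin{proof}
Consider spatially smooth noise and a probability measure $\pi$ on paths, and
put
\[
\mathcal W=\int e^{\beta\int_0^TB(dr,X_r)-\beta^2q(0)T/2}\pi(dX),\qquad
\mathcal I=\beta^2\int_0^Tq(X_r-X_r')dr .
\]
Suppose that $\pi^{\otimes2}[e^{2\mathcal I}]\le C_0$. Let
$\langle\mathcal I\rangle$ be the average of $\mathcal I$ over two independent
samples from the normalized measure defining $\mathcal W$. Then
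$\E\mathcal W=1$, $\E\mathcal W^2\le C_0$ and
$\E[\mathcal W^2\langle\mathcal I\rangle]
=\pi^{\otimes2}[\mathcal Ie^{\mathcal I}]\le C_0$. By the Paley-Zygmund and
Markov inequalities, the event
$\{\mathcal W\ge\frac12,\ \langle\mathcal I\rangle\le32C_0^2\}$ has probability
at least $1/(8C_0)$. For $\xi$ in this event and $\zeta\in L^2$, the Jensen and
Cauchy-Schwarz inequalities give
\[
\log\mathcal W(\xi+\zeta)\ge-\log2-6C_0\|\zeta\|_{L^2}.
\]
By the Gaussian isoperimetric inequality \cite{borell}, $\log\mathcal W$ has a
Gaussian lower tail. Hence $\E\mathcal W^{-n}\le C(n,C_0)$.

(i) Under {\bf(H2)}, $\mathcal I$ is bounded. Under {\bf(H1)}, mollify the
noise, so that $\int q=1$, and let $\pi$ be the Brownian bridge or the bridge
conditioned to stay positive. By Lemma \ref{bridge}, for every fixed path $X'$,
\[
\pi\Big[\int_{r_0}^{r_1}q(X_r-X_r')dr\,\Big|\,X_r,\ r\le r_0\Big]
\le C\sqrt{r_1-r_0}.
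\]
Khasminskii's lemma, applied on short intervals, bounds
$\pi^{\otimes2}[e^{2\mathcal I}]$ independently of the mollifier. Fatou's lemma
gives the claim.

(ii) Run the paths from their endpoint $x$. Given its final value, the first
coordinate is a positive bridge, and the other coordinates are Brownian
motions. So the conditional expectation of $\int_{r_0}^Tq(X_r-X'_r)dr$ is at
most
\[
C\int_{r_0}^T(1+r-r_0)^{-(d-1)/2}\big(1+(r-r_0)\wedge(T-r)\big)^{-1/2}dr\le C ,
\]
because $d\ge3$. For small $\beta$, Khasminskii's lemma gives
$\pi^{\otimes2}[e^{(p+1)^2\mathcal I}]\le2$. This bounds $\E\mathcal W^{-1}$.
By H\"older's inequality it also bounds
$\E\mathcal W^{p+1}=\pi^{\otimes(p+1)}[\exp\sum_{i<j}\mathcal I(X^i,X^j)]$.
\end{proof}

\section{The Feynman-Kac formula and transport of mass}

In this section either {\bf(H1)} or {\bf(H2)} holds. The identities below hold
almost surely at each point. By Fubini's theorem they hold almost surely at
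almost every point, which is all that is needed when we integrate them.

\begin{proposition}\label{FK}
For $0\le s<t$ and $x\in\R^d$,
\begin{equation}\label{fk}
u(t,x)=M_s^{t,x}\Big[u(s,X_s)\exp\Big(-\int_s^tK(u(r,X_r))dr\Big)\Big].
\end{equation}
\end{proposition}

\begin{proof}
We begin with a pathwise fact. Let $g,S,V\ge0$, with $V$ locally bounded, and
suppose that for $s<t'\le t$,
\begin{equation}\label{duh}
w(t',x)=M_s^{t',x}[g(X_s)]+\int_s^{t'}M_r^{t',x}[(S-Vw)(r,X_r)]dr,
\end{equation}
where the terms containing $g$, $S$ and $V|w|$ are finite. Put
$E_r=\exp(-\int_r^tV(r',X_{r'})dr')$. Then
\begin{equation}\label{duh2}
w(t,x)=M_s^{t,x}[g(X_s)E_s]+\int_s^tM_r^{t,x}[S(r,X_r)E_r]dr .
\end{equation}
Indeed, insert \eqref{duh} into
$\mathcal J=\int_s^tM_r^{t,x}[(Vw)(r,X_r)E_r]dr$. By {\bf(P1)} and the identity
$\int_r^tV(r',X_{r'})E_{r'}dr'=1-E_r$,
\begin{align*}
\mathcal J&=M_s^{t,x}[g(X_s)(1-E_s)]
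+\int_s^tM_r^{t,x}[(S-Vw)(r,X_r)(1-E_r)]dr\\
&=w(t,x)-M_s^{t,x}[g(X_s)E_s]-\int_s^tM_r^{t,x}[S(r,X_r)E_r]dr+\mathcal J .
\end{align*}

Now regard \eqref{spde} as the linear equation with the adapted source $-k(u)$,
whose second moment is bounded. The stochastic Fubini theorem and uniqueness
for the linear equation give
\begin{equation}\label{duhu}
u(t,x)=M_s^{t,x}[u(s,X_s)]-\int_s^tM_r^{t,x}[k(u(r,X_r))]dr.
\end{equation}
This is \eqref{duh} with $S=0$ and $V=K(u)$.
\end{proof}

\begin{lemma}\label{comp}
Let $g$ be bounded with $0\le g\le u(s,\cdot)$, let $V\ge0$ be locally bounded,
and put
\[
\underline u(t,x)=M_s^{t,x}\Big[g(X_s)\exp\Big(-\int_s^tV(r,X_r)dr\Big)\Big].
\]
If $V\ge K(\underline u)$, then $u\ge\underline u$. Here $g$ and $V$ may be
random.
\end{lemma}

\begin{proof}
By {\bf(P1)}, $\underline u(t,x)=M_s^{t,x}[g(X_s)]
-\int_s^tM_r^{t,x}[(V\underline u)(r,X_r)]dr$. Subtract this from
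\eqref{duhu}. Then $w=u-\underline u$ satisfies \eqref{duh} with initial value
$u(s,\cdot)-g\ge0$, source $(V-K(\underline u))\underline u\ge0$ and potential
$(k(u)-k(\underline u))/(u-\underline u)\ge0$, the last being taken as $0$ where
$u=\underline u$. This potential is locally bounded, since $k$ is $C^1$ and
$\underline u$ is at most a multiple of the continuous field $M_s^{t,x}[1]$.
So $w\ge0$ by \eqref{duh2}.
\end{proof}

We record two consequences of \eqref{fk}. For $v\in\R$, put
\begin{equation}\label{frame}
U(t,y)=e^{vy_1}u(t,y+vt\ee),\qquad
\cM_s^{t,y}=e^{-v^2(t-s)/2}\widetilde M_s^{t,y}.
\end{equation}
By {\bf(P2)},
\begin{equation}\label{fkU}
U(t,y)=\cM_s^{t,y}\Big[U(s,Y_s)
\exp\Big(-\int_s^tK(u(r,Y_r+vr\ee))dr\Big)\Big].
\end{equation}
Next, let $\mathcal R_b=\{r\ee:r\ge b\}$. Drop the killing in \eqref{fk}, cover
$\mathcal R_b$ by unit intervals and use {\bf(P3)}. This gives
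\begin{equation}\label{ray}
\E\Big[\sup_{[s+1,s+2]\times\mathcal R_b}u\ \Big|\ \cF_s\Big]
\le C\int u(s,y)e^{-{\rm dist}(y,\mathcal R_b)^2/8}dy .
\end{equation}

We now show that mass travels at any speed at the cost predicted by the linear
equation, until it saturates. Let $\gamma$ be a number such that
\begin{equation}\label{gamma}
\liminf_{N\to\infty}N^{-1}\E\log G(0,0;N,0)\ge\gamma .
\end{equation}
With $Q=[0,1]^d$, put
\[
A(t,x)=\int_{x+Q}(u(t,y)\wedge1)dy,\qquad
\mathcal L(t,x)=\int_{x+Q}\log(u(t,y)\wedge1)dy .
\]
Jensen's inequality gives $\mathcal L\le\log A\le0$.

\begin{proposition}\label{transport}
Let $v\in\R$ and $\mu<\gamma-v^2/2$. There are $N\ge1$ and an almost surely
finite $\cF_0$-measurable random variable $\Xi$, with space-time translates
$\Xi(t,x)$, having the following property. If $s\ge0$,
$t-s\in\{N,2N,\dots\}$ and $|x-x'-v(t-s)\ee|\le L$, then
\[
\mathcal L(t,x)\ge\min\{\log A(s,x')+\mu(t-s)-\eta,\ 0\}-\Xi(t,x),
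\]
where $\eta\ge0$ is random and $\E\eta\le C(v,\mu,L)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We estimate one block of length $N$. Let
$\psi(r,x)=M_0^{r,x}[1]$. For $\ve>0$, let $G_\ve(y,x)$ be the kernel
$G(0,y;N,x)$ with each path weighted by $\exp(-\int_0^NK(\ve\psi(r,X_r))dr)$.
Denote by $G_\ve^s$ its translate to the block $[s,s+N]$. Apply Lemma
\ref{comp} with $g=u(s,\cdot)\wedge\ve$ and the translate of $V=K(\ve\psi)$.
Its hypothesis holds because $\underline u\le\ve\psi$. Thus
\begin{equation}\label{block}
u(s+N,x)\ge\int(u(s,y)\wedge\ve)\,G_\ve^s(y,x)dy .
\end{equation}
By Jensen's inequality,
\[
0\le\log\frac{G(0,y;N,x)}{G_\ve(y,x)}\le
\int_0^N\!\!\int\frac{G(0,y;r,z)G(r,z;N,x)}{G(0,y;N,x)}K(\ve\psi(r,z))\,dz\,dr .
\]
By H\"older's inequality, {\bf(P3)}, Lemma \ref{moments}(i) and \eqref{Kbound},
the right side has expectation at most $C_N(\ve+\ve^p)$. So
$\E|\log G_\ve(y,x)|$ is bounded for bounded $|x-y|$, and by {\bf(P2)},
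\[
\E\log G_\ve(y,x)\ge\E\log G(0,0;N,0)-\frac{|x-y|^2}{2N}-C_N(\ve+\ve^p).
\]
By \eqref{gamma} we can choose $N$ large, then $\ve\le1$ small, and then
$H\ge0$ large, so that
\[
\Gamma=\int_{vN\ee+Q}\min\Big\{H,\int_Q\log G_\ve(y,x)dy\Big\}dx
\qquad\text{satisfies}\qquad\E\Gamma>\mu N .
\]

{\bf Step 2.} We iterate. Let $n=(t-s)/N$, $t_j=t-jN$, $x_j=x-jvN\ee$, and
\[
b_j=\int_{x_j+Q}\log\big((u(t_j,y)/\ve)\wedge1\big)dy .
\]
For $j\ge1$ let $\Gamma_j$ be the translate of $\Gamma$ by $(t_j,x_j)$. These
variables are i.i.d. Use \eqref{block}, Jensen's inequality, and the bound
$\min\{b+w,0\}\ge\min\{b,-H\}+\min\{w,H\}$. We obtain
\[
b_{j-1}\ge\min\{b_j,-H\}+\Gamma_j,\qquad1\le j\le n-1 .
\]
In the earliest block we may assume $A(s,x')>0$. There we apply Jensen's
inequality with the probability measure $\nu$ proportional to
$(u(s,y)\wedge1)dy$ on $x'+Q$. It gives
\[
b_{n-1}\ge\log A(s,x')-\eta,\qquad
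\eta=\int_{x_{n-1}+Q}\int|\log G_\ve^s(y,z)|\,\nu(dy)\,dz .
\]
Since $\nu$ is independent of $G_\ve^s$, we have $\E\eta\le C(v,\mu,L)$.

By the law of large numbers, $\Xi_0=\sup_{m\ge0}\sum_{j=1}^m(\mu N-\Gamma_j)$
is finite. The recursion yields
\begin{align*}
b_0&\ge\min\Big\{b_{n-1}+\sum_{j=1}^{n-1}\Gamma_j,\
-H+\min_{0\le m\le n-1}\sum_{j=1}^m\Gamma_j\Big\}\\
&\ge\min\{\log A(s,x')-\eta+(n-1)\mu N,\ 0\}-H-\Xi_0 .
\end{align*}
When $\mu<0$, the last step uses $\log A(s,x')-\eta\le0$. Since
$\mathcal L(t,x)\ge\log\ve+b_0$, we may take
$\Xi(t,x)=\Xi_0+H+|\mu|N-\log\ve$.
\end{proof}

The last lemma of this section converts mass of order one into a point at which
$u$ exceeds a prescribed level.

\begin{lemma}\label{level}
Suppose that \eqref{gamma} holds with $\gamma>0$. For all
$\theta,\delta,\delta'>0$ there is $\tau$ such that
\[
P\big(A(s,r\ee)\ge\delta,\ R_\theta(s+\tau)<r\big)\le\delta'
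\qquad\text{for all }s\ge0,\ r\in\R .
\]
\end{lemma}

\begin{proof}
Take $N,\ve,\Xi$ from the preceding proof with $v=0$ and $\mu=\gamma/2$. Put
$\Theta(t,x)=\int_{x+Q}\log G_\ve^t(y,x)dy$. By \eqref{block},
\begin{equation}\label{last}
\log u(t+N,x)\ge\log\ve+\mathcal L(t,x)+\Theta(t,x).
\end{equation}
We claim that $\Theta(0,0)$ is not essentially bounded above. Fix $\lambda>0$,
and let $\zeta_h$ be $\lambda/h$ times the indicator of the product of
$[N-h,N]$ with a large fixed ball. Shift $\xi$ by $\zeta_h$. By {\bf(P4)},
$\psi$ is unchanged before time $N-h$ and grows by a factor at most
$e^{\beta\lambda}$ afterwards. So the shifted kernel $G_\ve(y,0)$ lies between
$G_{\ve e^{\beta\lambda}}(y,0)$ and $e^{\beta\lambda}G_\ve(y,0)$. Since paths
are continuous, it converges to the latter as $h\to0$. By dominated
convergence, the shifted $\Theta(0,0)$ converges to
$\Theta(0,0)+\beta\lambda$. The laws of $\xi$ and $\xi+\zeta_h$ are
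equivalent and $\lambda$ is arbitrary, so the claim follows.

The variables $\Theta(t,x)$ and $\Xi(t,x)$ are independent. Hence
$\Theta-\Xi\ge\log(\theta/\ve)$ with positive probability. White noise is
ergodic under translation by $\ee$. So for large $L$, with probability at least
$1-\delta'/2$, this inequality holds at one of the points $(t,(r+j)\ee)$,
$1\le j\le L$.

Apply Proposition \ref{transport} to these $L$ points, with $x'=r\ee$. Choose
$t-s$ so large that, with probability at least $1-\delta'/2$, all $L$ variables
$\eta$ are smaller than $\log\delta+\mu(t-s)$. If also $A(s,r\ee)\ge\delta$,
then $\mathcal L\ge-\Xi$ at these points. Now \eqref{last} proves the lemma
with $\tau=t-s+N$.
\end{proof}

\section{Tracy-Widom fluctuations of the front on the line}

Let $F_4$ be the GSE Tracy-Widom distribution function, normalized as in
\cite{br}:
\[
F_4(z)=\exp\Big(-\frac12\int_z^\infty(x-z)\mathsf q(x)^2dx\Big)
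\cosh\Big(\frac12\int_z^\infty\mathsf q(x)dx\Big),
\]
where $\mathsf q$ is the Hastings-McLeod solution of the Painlev\'e II equation.

\begin{theorem}\label{thm1}
Assume {\bf(H1)}, {\bf(A)}, {\bf(B)} and $\rho>\beta^4/24$. Let
$c=\sqrt{2\rho-\beta^4/12}$. Then for every $\theta>0$ and $z\in\R$,
\[
\lim_{t\to\infty}P\Big(R_\theta(t)\le
ct+\frac zc\Big(\frac{\beta^4t}2\Big)^{1/3}\Big)=F_4(z).
\]
\end{theorem}

Passing to $u(\beta^{-4}t,\beta^{-2}x)$, we may assume $\beta=1$. The scaling
changes the width of the slab in {\bf(B)}, but the only lower bound on $u_0$
used in this section is $A(0,0)>0$.

We work in the frame \eqref{frame} with $v=c$, and write $\ell=t^{1/3}$. The
kernel $\cG$ of $\cM$ is the fundamental solution of the stochastic heat
equation with the constant potential $\rho-c^2/2=1/24$. Let $\cG^w$ be the part
of it carried by paths which stay above $w$. For weights $g,g'\ge0$ write
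\[
\cG^w(s,g;t,g')=\iint g(y)\,\cG^w(s,y;t,x)\,g'(x)\,dy\,dx ,
\]
and similarly for $\cG$. Let $\chi$ be a random variable such that
$2^{1/3}\chi$ has distribution function $F_4$. We must prove that
$c(R_\theta(t)-ct)/\ell\Rightarrow\chi$.

We use three known results on the equation
$\partial_tZ=\frac12\partial_x^2Z+Z\xi$.
\begin{description}
\item[(K1)] (Corwin and Ghosal \cite{cg1,cg2}.) On $\R$ with
$Z(0,\cdot)=\delta_0$, both tails of $t^{-1/3}(\log Z(t,0)+t/24)$ decay at least
exponentially, uniformly for large $t$.
\item[(K2)] (Imamura, Mucciconi and Sasamoto \cite{ims}.) Let $Z_{\rm Neu}$ be
the solution on $[0,\infty)$ with $\partial_xZ_{\rm Neu}(t,0)=0$ and initial
value $\delta_0$. Then $t^{-1/3}(\log Z_{\rm Neu}(t,0)+t/24)\Rightarrow\chi$.
\item[(K3)] (Parekh \cite{parekh}.) Let $Z_{\rm Dir}$ be the solution on
$[0,\infty)$ with $Z_{\rm Dir}(t,0)=0$ and initial value $e^{W(x)-x/2}$, where
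$W$ is an independent Brownian motion. For each $t>0$,
$\lim_{x\downarrow0}Z_{\rm Dir}(t,x)/x$ has the law of $Z_{\rm Neu}(t,0)$.
\end{description}
The convention for a Dirac mass at the boundary only affects a constant factor,
which plays no role here. By {\bf(K1)},
\begin{equation}\label{k1}
\E|\log\cG(0,0;t,0)|\le C\ell\qquad\text{for large }t .
\end{equation}
In particular \eqref{gamma} holds with $\gamma=c^2/2$. By {\bf(K2)} and
{\bf(K3)},
\begin{equation}\label{k2}
\ell^{-1}\log D(t)\Rightarrow\chi,\qquad
D(t)=\lim_{x\downarrow0}\frac1x\int_0^\infty e^{W(y)-y/2}\cG^0(0,y;t,x)dy .
\end{equation}

We first derive a maximal inequality from \eqref{k1}.

\begin{lemma}\label{max}
Fix $\kappa\in(0,1]$ and let $e_a(y)=e^{-\kappa|y-a|}$. Uniformly over
$|a|,|b|\le\sqrt t$ and over deterministic sets $S\subset[0,t]$ with at most
$2t$ elements,
\[
\max_{s\in S}\log\cG(0,e_a;s,e_b)\le O_P(\ell),\qquad
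\max_{s\in S}\log\cG(s,e_a;t,e_b)\le O_P(\ell).
\]
\end{lemma}

\begin{proof}
By time reversal it suffices to prove the first bound. Let $T=t/\kappa^2$.
Endpoints with $|y-a|>\kappa T$ or $|x-b|>\kappa T$ contribute at most
$Ce^{t/24-t}$ in expectation for each $s$, and can be discarded. For the
remaining endpoints, both weights are at most $Cg$, where $g(y)=e^{-y^2/2T}$.

Let $\sigma$ be the first $s\in S$ with $\cG(0,g;s,g)>e^{\Lambda\ell}$. On
$\{\sigma=s\}$, let $\nu$ be the probability measure proportional to
$g(y)\cG(0,y;s,x)g(x)\,dy\,dx$. Write
\[
\cG(-T,0;0,y)=g(y)e^{h(y)},\qquad
\cG(s,x;2T,0)=e^{-x^2/(4T-2s)}e^{h'(x)}\ge g(x)e^{h'(x)}.
\]
By {\bf(P1)} and Jensen's inequality,
\[
\log\cG(-T,0;2T,0)\ge\Lambda\ell+\int(h(y)+h'(x))\,\nu(dy,dx)
\qquad\text{on }\{\sigma=s\}.
\]
This event and $\nu$ depend only on the noise in $[0,s]$, so they are
independent of $h$ and $h'$. By {\bf(P2)} and \eqref{k1}, $\E|h(y)|$ and
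$\E|h'(x)|$ are at most $C\ell$. Taking expectations and summing over $s$, we
get $\Lambda\ell\,P(\sigma<\infty)\le C\ell$.
\end{proof}

From now on $\kappa=\min\{c,1/4\}$, so that $U(0,\cdot)\le Ce_0$. Put
\[
J(t)=\cG^0(0,\one_I;t,\one_I).
\]
Lemma \ref{moments}(i) and Jensen's inequality give the following gluing
estimate. If $g,g'\ge0$ are supported in $w+I$ and are independent of the noise
in $[s,s+1]$, then
\begin{equation}\label{glue}
\log\cG^w(s,g;s+1,g')\ge\log\int g+\log\int g'-\eta,\qquad\E|\eta|\le C .
\end{equation}
In the same way, cutting $[0,\tau]$ into pieces with lengths in $[1,2]$ and
requiring the path to be in $I$ at the cuts, we obtain
\begin{equation}\label{crude}
\E(\log J(\tau))^-\le C\tau,\qquad\tau\ge1 .
\end{equation}
The next lemma compares $J$ with partition functions whose wall and endpoints
have been moved by $O(\ell)$.

\begin{lemma}\label{move}
Let $\Lambda\ge1$, $z\in\R$ and $\ve>0$. There is $\Lambda'$ such that for all
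large $t$, all $|a|,|b|,|w|\le\Lambda\ell$, all $\tau\ge\ell$ and all $r\ge0$,
\begin{align*}
P\big(\log\cG^w(0,e_a;t,e_b)>z\ell\big)
\le{}&P\Big(\log J(t+2\tau+2)>(z-\ve)\ell-\frac{(\Lambda'\ell)^2}\tau-2r\Big)\\
&+2P(\log J(\tau)<-r)+\ve .
\end{align*}
\end{lemma}

\begin{proof}
Endpoints with $|y-a|>\Lambda''\ell$ or $|x-b|>\Lambda''\ell$ contribute at
most
\[
e^{-\kappa\Lambda''\ell/2}\,\cG(0,e_a^{1/2};t,e_b^{1/2}).
\]
By Lemma \ref{max} we can choose $\Lambda''$ so that this is at most
$\frac12e^{z\ell}$ with probability at least $1-\ve/2$. Put
$\Lambda'=2\Lambda+\Lambda''$, and translate space so that $w=1$. If the
preceding bound holds and $\cG^w(0,e_a;t,e_b)>e^{z\ell}$, there are integers
$0\le i,j\le\Lambda'\ell$ with
\[
\cG^0(0,\one_{i+I};t,\one_{j+I})\ge e^{z\ell}/(C\ell^2).
\]
Choose $(i,j)$ as a function of the noise in $[0,t]$.

Let $J'=\cG^0(-\tau-1,\one_I;t+\tau+1,\one_I)$, which has the law of
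$J(t+2\tau+2)$. Keep only the paths which lie in $i+I$ at times $-1$ and $0$,
and in $j+I$ at times $t$ and $t+1$. Require also that they stay above the
segment from $(-\tau-1,0)$ to $(-1,i)$, and above the segment from $(t+1,j)$ to
$(t+\tau+1,0)$.

The noise in the two outer pieces is independent of $(i,j)$, and the slopes of
the segments are at most $\Lambda'\ell/\tau\le\Lambda'$ in absolute value. By
{\bf(P2)}, conditionally on $(i,j)$, the total weight of each outer piece is at
least $\exp(-(\Lambda'\ell)^2/2\tau-\Lambda')$ times a copy of $J(\tau)$. Apply
\eqref{glue} on $[-1,0]$ and then on $[t,t+1]$. If both copies of $J(\tau)$ are
at least $e^{-r}$, we obtain
\[
\log J'\ge z\ell-\log(C\ell^2)-\frac{(\Lambda'\ell)^2}\tau-2\Lambda'-2r
-\eta_1-\eta_2,\qquad\E|\eta_1|+\E|\eta_2|\le C .
\]
Markov's inequality for $\eta_1+\eta_2$ finishes the proof.
\end{proof}

\begin{proposition}\label{half}
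We have $\ell^{-1}\log J(t)\Rightarrow\chi$. Moreover, if $a,b,w$ are
deterministic and of order $O(\ell)$, then for every $z$,
\[
\limsup_{t\to\infty}P\big(\log\cG^w(0,e_a;t,e_b)>z\ell\big)\le P(\chi>z).
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{sandwich}
\log J(t)-O_P(1)\le\log D(t+1)\le\log\cG^0(0,e_0;t,e_0)+O_P(1).
\end{equation}
Split the integral which defines $D(t+1)$ at time $t$, and let $x\le1$. The
weight $e^{W(y)-y/2}$ lies between random multiples of $\one_I$ and of $e_0$.
The function $y\mapsto p_1^+(y,x)/x$ lies between $C^{-1}\one_I$ and $Ce_0$.
The upper bound follows from Markov's inequality conditionally on $\cF_t$ and
$W$. The lower bound follows from Jensen's inequality and Lemma
\ref{moments}(i). Both bounds are uniform in $x$, so they pass to the limit.

By \eqref{k2} and \eqref{sandwich}, for every $z$,
\begin{equation}\label{both}
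\limsup_{t\to\infty}P(\log J(t)>z\ell)\le P(\chi>z)\le
\liminf_{t\to\infty}P\big(\log\cG^0(0,e_0;t,e_0)>z\ell\big).
\end{equation}
We now apply Lemma \ref{move} twice. First take $a=b=w=0$, $z$ very negative,
$\tau=\ell$, and $r$ a large multiple of $\ell$. The numbers $t+2\tau+2$ cover
all large times, so \eqref{crude} and \eqref{both} give
$-\log J(t)\le O_P(t^{1/3})$.

Next take $\tau=t^{1/2}$ and $r=t^{1/4}$. By what we have just proved,
$P(\log J(\tau)<-r)\to0$. Also $\ell^2/\tau$ and $r$ are $o(\ell)$. Hence for
large $t$,
\[
P\big(\log\cG^w(0,e_a;t,e_b)>z\ell\big)\le
P\big(\log J(t+2\sqrt t+2)>(z-2\ve)\ell\big)+2\ve .
\]
Since $F_4$ is continuous, this and \eqref{both} prove both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $z\in\R$ and $\ve>0$. In the moving frame, \eqref{ray} gives
\begin{equation}\label{ray1}
\E\big[\sup\{u(r,x):\ s+1\le r\le s+2,\ x\ge cs+b\}\ \big|\ \cF_s\big]
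\le Ce^{-cb}\int U(s,y)e_b(y)dy .
\end{equation}

{\bf Step 1.} We bound the front from above by placing a wall behind it. Let
$b=z\ell$ and $w=-\Lambda\ell$. Divide $[0,t-1]$ by equally spaced times
$0=s_0<\dots<s_n=t-1$, with $n=\lceil t-1\rceil$. Represent
$\int U(t-1,y)e_b(y)dy$ by \eqref{fkU}. Paths which stay above $w$ contribute
at most $C\cG^w(0,e_0;t-1,e_b)$.

Any other path visits $(-\infty,w]$ during some interval $[s_i,s_{i+1}]$. Use
\eqref{fkU} on $[0,s_i]$ and drop the killing after $s_i$. Such paths contribute
at most $T_i=\cG(s_{i+1},g_i;t-1,e_b)$, where
\[
g_i(y)=\cM_{s_i}^{s_{i+1},y}\big[U(s_i,Y_{s_i});\ \min Y\le w\big].
\]
Since $f$ is bounded above, $\E u(s,x)\le Ct$ for $s\le t$. So
$\E U(s,y)\le Cte^{cy}$. Let $W^*$ be the maximum modulus of a Brownian motion
on $[0,1]$. By {\bf(P1)},
\[
\E g_i(y)\le Ct\,\E\big[e^{c(y+W^*)};\ W^*\ge y-w\big]
\le Ct\,e^{cw}e^{-c|y-w|}.
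\]
The weight $g_i$ is independent of the noise after $s_{i+1}$. Condition on that
noise and use Markov's inequality. With probability at least $1-C/t$,
\[
T_i\le t^3e^{cw}\,\cG(s_{i+1},e_w;t-1,e_b)\qquad\text{for all }i .
\]
By Lemma \ref{max}, $\log\sum_iT_i\le-c\Lambda\ell+O_P(\ell)$, and the
tightness bound does not depend on $\Lambda$. Choose $\Lambda$ so that
$\sum_iT_i\le e^{(cz-\ve)\ell}$ with probability at least $1-\ve$ for large
$t$.

If also $\cG^w(0,e_0;t-1,e_b)\le e^{(cz-\ve)\ell}$, then the right side of
\eqref{ray1} with $s=t-1$ is at most $Ce^{-\ve\ell}$. Proposition \ref{half}
now gives
\begin{equation}\label{upper}
\limsup_{t\to\infty}P(R_\theta(t)>ct+z\ell)\le P(\chi>cz-\ve)+\ve .
\end{equation}

{\bf Step 2.} We find a wall ahead of the front beyond which the killing is
negligible. Now let $w=\Lambda\ell$, with a new constant $\Lambda>|z|$. By
\eqref{fkU}, $\int U(s,y)e_w(y)dy\le C\cG(0,e_0;s,e_w)$. Apply \eqref{ray1}
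with $b=w$ at the integers $s\in[0,t]$, and then Markov's inequality and Lemma
\ref{max}. If $\Lambda$ is large, then for large $t$ the event
\[
\mathcal E=\{u(r,x)\le e^{-\ell}\text{ whenever }1\le r\le t,\ x\ge cr+w\}
\]
has probability at least $1-\ve$. On $\mathcal E$, by \eqref{Kbound}, the
integral of $K(u)$ along any path in this region is at most $1$.

{\bf Step 3.} We carry mass to this wall, along it, and back to the front. Fix
$0<\delta<\ve/(3\Lambda)$, and let $\tau$ be a constant to be chosen at the end.
We use Proposition \ref{transport} with the two pairs
\[
(v,\mu)=(c+\delta,\,-c\delta-\delta^2)\qquad\text{and}\qquad
(v,\mu)=(c-\delta,\,c\delta-\delta^2).
\]
Both are admissible because $\gamma=c^2/2$. Choose $t_1<t_2<t_3=t-\tau$ such
that
\[
t_1=w/\delta+O(1),\qquad t_3-t_2=(w-z\ell)/\delta+O(1),
\]
and such that these two durations are multiples of the respective block
lengths. The first pair, started from $A(0,0)>0$, gives
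\[
\log A(t_1,ct_1+w+1)\ge-(c+\delta)w-O_P(1).
\]
On $[t_1,t_2]$, keep in \eqref{fkU} only the paths which stay above $w$ and lie
in $w+I$ at the times $t_1$, $t_1+1$ and $t_2$. Use \eqref{glue} on
$[t_1,t_1+1]$. On $w+I$ the ratio of $U$ to $u$ is comparable to $e^{cw}$, so
on $\mathcal E$ we obtain
\[
\log A(t_2,ct_2+w+1)\ge-(c+\delta)w+\log J'-O_P(1),
\]
where $J'$ has the law of $J(t_2-t_1-1)$. Since $t_2-t_1\sim t$, Proposition
\ref{half} gives $\ell^{-1}\log J'\Rightarrow\chi$.

The second pair gains $(c-\delta)(w-z\ell)+O(1)$. Therefore, on $\mathcal E$,
\[
\log A(t_3,ct_3+z\ell)\ge
\min\{\log J'-cz\ell-3\delta\Lambda\ell-O_P(1),\ 0\}-\Xi(t_3,ct_3+z\ell).
\]
If $\log J'>(cz+\ve)\ell$, the minimum is zero outside an event of vanishing
probability. The law of $\Xi$ depends neither on $t$ nor on $\tau$. Choose $H$
with $P(\Xi>H)\le\ve$. Then take $\tau$ from Lemma \ref{level}, for the mass
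$e^{-H}$ and the error $\ve$. We conclude that
\begin{equation}\label{lower}
\liminf_{t\to\infty}P\big(R_\theta(t)\ge c(t-\tau)+z\ell\big)
\ge P(\chi>cz+\ve)-3\ve .
\end{equation}
Since $z$ and $\ve$ are arbitrary and $F_4$ is continuous, \eqref{upper} and
\eqref{lower} prove the theorem.
\end{proof}

\begin{remark}
The limit depends on $f$ only through $f'(0)$. The nonlinearity is nevertheless
essential. It enters Step 1 through the bound $\E u\le Ct$, which makes paths
that fall far behind the front negligible. This confines the polymer to a
half-space and selects the law $F_4$.
\end{remark}

\section{Bounded fluctuations of the front in dimension $d\ge3$}

In this section $c=\sqrt{2\rho}$ and $m(t)=ct-\frac3{2c}\log t$.

\begin{theorem}\label{thm2}
Assume {\bf(H2)}, {\bf(A)} and {\bf(B)}. There is $\beta_0>0$, depending only
on $d$, $\phi$ and $f$, such that for $\beta\le\beta_0$ and every $\theta>0$,
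\[
\lim_{L\to\infty}\limsup_{t\to\infty}P\big(|R_\theta(t)-m(t)|>L\big)=0 .
\]
\end{theorem}

\begin{proof}
Choose $\beta_0$ so that Lemma \ref{moments}(ii) applies and
$\beta_0^2q(0)<2\rho$. By Jensen's inequality, \eqref{gamma} then holds with
$\gamma=\rho-\beta^2q(0)/2>0$.

{\bf Step 1.} We bound the front from above. By concavity, for $\Lambda\ge1$,
\[
\E f(u)\le f(\E u)\le\Lambda f(\E u/\Lambda).
\]
So $\E u$ is a subsolution of the deterministic equation with nonlinearity
$\Lambda f(\cdot/\Lambda)$. Take $\Lambda$ so large that the positive zero of
this function exceeds $\sup u_0$. Then $\E u$ lies below the one-dimensional
solution started from a step of that height. The front of this solution is at
$m(t)+O(1)$, and ahead of the front the solution lies below the minimal
travelling wave, whose tail is $O(ye^{-cy})$ \cite{kpp,bramson}. Thus
\[
\E u(t,y)\le C\min\{1,e^{-c(y_1-m(t))/2}\},\qquad t\ge1 .
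\]
By \eqref{ray} with $s=t-1$, we get $P(R_\theta(t)>m(t)+L)\to0$ as
$L\to\infty$, uniformly in $t\ge2$.

{\bf Step 2.} We construct a subsolution. Fix a large $t$ and use the frame
\eqref{frame} with $v=m(t)/t\ge3c/4$. Put $\alpha=\rho-v^2/2$. Then
$e^{\alpha t}$ is comparable to $t^{3/2}$. Since
$\alpha s-\frac32\log(1+s)$ is convex, $e^{\alpha s}\le C(1+s)^{3/2}$ on
$[0,t]$.

Let $\cM^+$ be the restriction of $\cM$ to paths whose first coordinate stays
positive. Put $g(y)=\one_I(y_1)$ and $\psi(s,y)=\cM_0^{+,s,y}[g(Y_0)]$. Its mean
is
\[
\bar\psi(s,y_1)=e^{\alpha s}\int_Ip_s^+(r,y_1)dr .
\]
From $p_s^+(r,r')\le Crr's^{-3/2}$ and the formula for $p^+$, we obtain
\begin{equation}\label{psibar}
\bar\psi(s,r)\le C(1+r)\quad(s\le t,\ r>0),\qquad
\bar\psi(t,r)\ge C^{-1}\quad(r\in I).
\end{equation}
We claim that for $0<\delta\le c_0\wedge1$ and $y_1>0$,
\begin{equation}\label{sub}
U(t,y)\ge\delta\big(\psi(t,y)-\Delta_\delta(y)\big),\qquad
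\Delta_\delta(y)=\int_0^t\cM_s^{+,t,y}[F(s,Y_s)]ds,
\end{equation}
where $F(s,y)=K(\delta e^{-vy_1}\psi(s,y))\,\psi(s,y)$.

To see this, define $\psi_n$ like $\psi$, with the wall replaced by killing at
rate $n$ on $\{y_1\le0\}$. Apply Lemma \ref{comp} with the initial value
$\delta e^{-vy_1}g\le u_0$ and the potential which in the moving frame is
\[
V=n\one_{\{y_1\le0\}}+K(\delta e^{-vy_1}\psi_n).
\]
The resulting $\underline u$ is at most $\delta e^{-vy_1}\psi_n$, so
$V\ge K(\underline u)$. The inequality $e^{-x}\ge1-x$ and {\bf(P1)} give
\eqref{sub} with this soft wall. As $n\to\infty$, both terms decrease to those
in \eqref{sub} by dominated convergence. The terms with $n=0$ are integrable,
since $e^{-vy_1}\psi_0$ is a solution of the linear equation with bounded
initial value.

{\bf Step 3.} We estimate the error. By \eqref{Kbound}, Lemma
\ref{moments}(ii) and \eqref{psibar},
\[
\E F(s,y)\le C\delta e^{-cy_1/2}\bar\psi(s,y_1).
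\]
Hence, by {\bf(P1)}, for $y_1\in I$,
\[
\E\Delta_\delta(y)\le C\delta\int_0^t\!\int_0^\infty
e^{\alpha(t-s)}p_{t-s}^+(r,y_1)\,e^{-cr/2}\,\bar\psi(s,r)\,dr\,ds .
\]
For $1\le s\le t-1$, the inner integral is at most
$Ct^{3/2}s^{-3/2}(t-s)^{-3/2}$. For the remaining $s$ it is bounded, by
\eqref{psibar}. So $\E\Delta_\delta(y)\le C\delta$.

Lemma \ref{moments}(ii) and \eqref{psibar} also give $\E\psi(t,y)^{-1}\le C$.
Therefore, for $y_1\in I$,
\[
P\big(U(t,y)<\delta^{3/2}\big)\le
P\big(\psi(t,y)<2\sqrt\delta\big)+P\big(\Delta_\delta(y)>\sqrt\delta\big)
\le C\sqrt\delta .
\]
By Fubini's theorem, with probability at least $1-C\sqrt\delta$ we have
$U(t,\cdot)\ge\delta^{3/2}$ on at least half of the cube $\ee+Q$. Thus
$-\log A(t,(m(t)+1)\ee)\le O_P(1)$.

By Lemma \ref{level}, for every $\ve>0$ there is $\tau$ such that
$P(R_\theta(t+\tau)<m(t))\le\ve$ for large $t$. Since
$m(t+\tau)\le m(t)+c\tau$, this is the required lower bound.
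\end{proof}

\begin{remark}
Condition {\bf(B)} is invariant under translations orthogonal to $\ee$. So
Theorem \ref{thm2} holds along every line parallel to $\ee$, uniformly in the
line. For $d=3$ the front is a two-dimensional interface. The difference of its
heights over two points remains tight as $t\to\infty$, however far apart the
points are taken.
\end{remark}

\end{document}
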